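\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\X}{\mathfrak X}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fA}{\mathfrak A}
\newcommand{\g}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
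\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\sO}{\mathscr O}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\sph}{\mathrm{sph}}
\newcommand{\ext}[1]{[\![\,#1\,]\!]}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\title[Mirror symmetry of line operators]{Mirror symmetry of line operators\\ for bow varieties of affine type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Three-dimensional mirror symmetry is expected to exchange two categories of line operators: constructible sheaves on the loop space of a quiver stack, and coherent sheaves on the mirror side. We prove the unipotent part of this conjecture of Hilburn and Yoo, in graded form, for all quivers of finite and affine type $A$, with arbitrary dimension and framing vectors. Namely, the category of unipotent vortex lines is equivalent to the category of coherent sheaves with nilpotent singular support on the derived bow stack of the mirror brane diagram. Hecke modifications go to tautological bundles. The key step winds a group of strands around a cylinder, and shows that spherical sheaves determine all Iwahori-equivariant ones. As applications, we obtain the derived category of the mirror bow variety as a localization of the category of vortex lines, and we show that morphisms between unipotent vortex lines are finitely generated over the Coulomb branch.
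\end{abstract}

\maketitle

\section{Introduction}

\subsection{3d mirror symmetry and line operators}
A circular brane diagram $D$ determines a bow variety $\X(D)$, and exchanging its D5 and NS5 branes gives the mirror $\X(D^!)$. Lyu and Rim\'anyi \cite{LR26} list a hierarchy of expected relations between the two. It begins with a bijection of fixed points and ends with equivalences of categories. They establish the relation that lives in degree-two cohomology, Goresky--MacPherson duality. This paper concerns the categorical end of the list.

A gauge theory with group $G$ and representation $N$ has two categories of line operators \cite{DGGH20}. The \emph{vortex lines} are constructible sheaves, or $D$-modules, on the loop space $N(\!(t)\!)/G(\!(t)\!)$. The second category contains the \emph{Wilson lines}. It consists of coherent sheaves on the space of $G$-connections on the punctured disc together with a flat section of the associated $N$-bundle. Hilburn and Yoo conjectured that mirror symmetry exchanges the two categories, see \cite{BrF19,HR23}. The endomorphisms of the trivial line form the Coulomb branch algebra in the first category and the Higgs branch algebra in the second. So the conjecture lifts the exchange of the two branches to an equivalence of categories.

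Hilburn and Raskin \cite{HR23} proved the conjecture for the basic abelian mirror pair. Braverman and Finkelberg \cite{BrF18} proved a weak form of a related statement for $GL_2$. We know of no earlier equivalence of this kind for a family of nonabelian gauge theories.

\subsection{Quiver diagrams and their mirrors}
We call a circular brane diagram a \emph{quiver diagram} if it has an NS5 brane, and if the two multiplicities adjacent to each D5 brane agree. Such a diagram encodes a framed cyclic quiver. The NS5 branes are the arrows, and each D5 brane is one framing vector. Every dimension vector and framing occurs, and a zero multiplicity gives a linear quiver. Let $\fN(D)=N/G$ be the stack of framed representations.

In Section~\ref{sec:vortex} we define the category $\cV(D)$ of \emph{unipotent vortex lines}. Its generators are obtained as follows. For each five-brane, choose a constructible sheaf on the loops of the corresponding piece of $\fN(D)$, equivariant for Iwahori subgroups on both sides. Then push their product forward to the loop space of $\fN(D)$. Morphisms are graded by Frobenius weights.

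On the mirror side, $\X(D^!)$ is the stable locus of a derived Hamiltonian reduction
\[
 \fM(D^!)=\mu^{-1}(0)/G_D,\qquad G_D=\prod_I GL_{d_I},
\]
the \emph{bow stack}. Here $I$ runs over the D3 intervals. A representation $V$ of $G_D$ gives a tautological bundle $\xi_V$, that is, a Wilson line. A bounded coherent complex on $\fM(D^!)$ has a singular support \cite{AG15}, consisting of pairs $(m,e)\in\mu^{-1}(0)\times\g_D$ with $e\cdot m=0$. Let $\cN$ be the set of such pairs with $e$ nilpotent.

\subsection{Results}

\begin{mainthm}[Mirror symmetry of line operators, Section~\ref{subsec:proofA}]\label{thm:A}
For every quiver diagram $D$ there is an equivalence of stable $\infty$-categories
\[
 \cV(D)\ \simeq\ \Coh^{\Gm}_{\cN}\bigl(\fM(D^!)\bigr).
\]
It sends the vortex line $W_V$, defined by Hecke modifications of type $V$ along the D3 intervals, to $\xi_V\otimes H^*(\mathcal B)$, where $\mathcal B$ is the flag variety of $G_D$.
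\end{mainthm}

The group $\Gm$ scales the symplectic form. The factor $H^*(\mathcal B)$ is present on both sides, because $W_V$ is by definition the pullback of a spherical line to Iwahori level. The correspondence between Wilson lines and vortex lines for these quivers was predicted by Assel and Gomis \cite{AsG15}. There is no dominance assumption on the dimension vector, so the theorem includes the ``ugly'' and ``bad'' theories of the physics literature.

\begin{mainthm}[Localization and finiteness, Section~\ref{subsec:proofB}]\label{thm:B}
Let $D$ be a quiver diagram.
\begin{enumerate}
\item The category $\Coh^{\Gm}(\X(D^!))$ is the idempotent completion of a Verdier quotient of $\cV(D)$.
\item For any two objects of $\cV(D)$, the space of morphisms of all degrees and weights is a finitely generated module over the Coulomb branch algebra of the quiver.
\end{enumerate}
\end{mainthm}

Theorem~\ref{thm:A} is not the whole Hilburn--Yoo conjecture. It is the graded $\ell$-adic form of the part lying over regular singular connections with unipotent monodromy, see Section~\ref{subsec:HY}. We prove nothing about other connections. We also do not treat unbalanced D5 branes in $D$, although those of $D^!$ are arbitrary.

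\subsection{Earlier work and the method}
We cut $D$ into single five-branes, prove an equivalence for each, and glue.

At the spherical level this strategy is due to Nakajima \cite{Nak24}, in the framework of relative Langlands duality \cite{BZSV24}. The spherical statement for one five-brane, Proposition~\ref{prop:sph}, is essentially known. For a D5 brane it is the mirabolic Satake equivalence \cite{BFGT21}. For an NS5 brane the dual variety is identified in \cite{Nak24}, and there is unpublished work of T.-H.~Chen and J.~Wang on the Godement--Jacquet case. We derive the form we need from a theorem of Ginzburg \cite{Gin25}.

Spherical objects and their Hecke translates only account for \emph{perfect} complexes, compare \cite{LPY25}. The main work of this paper is to reach all coherent sheaves. Theorem~\ref{thm:cyl} does this by an elementary argument with affine braids. It is modeled on Rozansky's construction of projectors as infinite twists \cite{Roz14}. Essential surjectivity then follows from a truncation argument in the spirit of Neeman \cite{Nee18}. Bezrukavnikov's equivalence \cite{Bez16} is the prototype of our local statement. We do not use it, and its graded form for $GL_d$ is recovered along the way. The gluing uses a theorem of Ben-Zvi and Nadler \cite{BZN21}.

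Webster \cite{Web19} describes coherent sheaves on resolved Coulomb branches by a convolution algebra built from certain vortex lines. That result is the closest antecedent of Theorem~\ref{thm:B}(1). It concerns the resolution, and does not see the mirror stack or its gauge group.

\subsection{Organization}
Section~\ref{sec:rec} fixes notation and states the results we quote. Section~\ref{sec:vortex} defines vortex lines and proves purity estimates. Section~\ref{sec:sph} treats one five-brane at the spherical level. Section~\ref{sec:cyl} contains the cylinder argument, and Section~\ref{sec:iw} treats one five-brane at the Iwahori level. Section~\ref{sec:main} proves the main theorems and discusses the Hilbert scheme.

\section{Recollections}\label{sec:rec}

\subsection{Bow stacks}\label{subsec:bow}
Let $v$ be a five-brane of a quiver diagram $D$, with multiplicities $l$ on its left and $r$ on its right. Put $V_L=\C^l$, $V_R=\C^r$ and $G_v=GL_l\times GL_r$. The brane contributes a smooth affine Hamiltonian $G_v$-variety $M_v$ to the bow variety of the \emph{mirror} diagram \cite{NT17}. Up to sign, its moment map is a pair $(B_L,B_R)\in\mathfrak{gl}_l\times\mathfrak{gl}_r$.
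\begin{itemize}
\item If $v$ is an NS5 brane, $M_v$ is the \emph{triangle}. Its points are $B_L$, $B_R$ and maps $\mathsf A\colon V_R\to V_L$, $\alpha\colon V_R\to\C$, $\beta\colon\C\to V_L$ with
\[
 B_L\mathsf A-\mathsf AB_R+\beta\alpha=0 .
\]
They are subject to two conditions. (S1): no nonzero $B_R$-stable subspace lies in $\ker\mathsf A\cap\ker\alpha$. (S2): no proper $B_L$-stable subspace contains $\im\mathsf A+\im\beta$.
\item If $v$ is a D5 brane, then $l=r$, and $M_v$ consists of the pairs $\mathsf C\colon V_R\to V_L$, $\mathsf C'\colon V_L\to V_R$. Here $B_L=\mathsf{CC}'$ and $B_R=\mathsf C'\mathsf C$.
\end{itemize}
We also allow an auxiliary \emph{empty brane}, with $l=r$ and $M_v=T^*GL_l$.

For a triangle with $l\ge r$, conditions (S1) and (S2) hold if and only if
\begin{equation}\label{eq:normal}
 \bigl[\mathsf A\ \ \beta\ \ B_L\beta\ \cdots\ B_L^{l-r-1}\beta\bigr]\quad\text{is invertible,}
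\end{equation}
see \cite[\S3]{NT17} and \cite[\S6.2]{LR26}. The case $l\le r$ is the transpose.

Let $\mu\colon\prod_vM_v\to\g_D$ have as its $I$-component the difference of the two endomorphisms of $\C^{d_I}$ supplied by the branes adjacent to $I$. The bow stack $\fM(D^!)$ is the quotient of the derived zero fiber of $\mu$ by $G_D$. Its stable locus is the smooth variety $\X(D^!)$, and $\C[\mu^{-1}(0)]^{G_D}$ is the Coulomb branch algebra of the quiver \cite{NT17}.

We let $\Gm$ scale $B_L$, $B_R$, $\alpha$, $\mathsf C'$ with weight one and fix the other maps. \emph{From now on $\Coh$ and $\Perf$ denote $\Gm$-equivariant bounded coherent complexes and perfect complexes.} Tensor products of categories are taken over graded vector spaces, and small categories are idempotent complete.

\subsection{Graded sheaves}
On the constructible side we work over $\mathbf F=\overline{\mathbf F}_q$, with coefficients $\overline{\mathbf Q}_\ell\cong\C$. Put $\cO=\mathbf F[\![t]\!]$ and $\cK=\mathbf F(\!(t)\!)$. We write $\Shv$ for the constructible graded sheaves of Ho and Li \cite{HL22}. They have the six operations and satisfy the decomposition theorem. Their morphism complexes are the usual $\ell$-adic ones, graded by Frobenius weights. All Ext groups below are assembled from the cohomology of classifying spaces of connected groups. So only even weights occur, and we discard half-integral Tate twists.

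A \emph{twist} of $F$ is $F\langle n\rangle=F[2n](n)$. Put
\[
 H^j(F,F')=\bigoplus_{n\in\Z}\Hom\bigl(F,F'\langle n\rangle[j]\bigr).
\]
The $n$th summand is the weight $2n$ part of $\Ext^{2n+j}(F,F')$. In particular, the cohomology of the classifying space of a connected linear group lies in $j=0$.

An object is \emph{pure} if it is a finite sum of twists of intersection complexes, each normalized to be the constant sheaf on an open set. For pure $P,P'$ we have $H^j(P,P')=0$ when $j>0$. For a family $\mathcal E$ of objects, $\ext{\mathcal E}$ denotes its closure under twists, extensions and direct summands. It need not be closed under shifts.

\subsection{Hecke categories}\label{subsec:hecke}
Let $G=GL_d$. An Iwahori subgroup $\Iw\subset G(\cO)$ is the stabilizer of a complete lattice chain $\cdots\subset L_i\subset L_{i+1}\subset\cdots$, where $tL_i=L_{i-d}$. Put
\[
 \cH=\Shv(\Iw\backslash G(\cK)/\Iw),\quad
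 \cS=\Shv(G(\cO)\backslash G(\cK)/G(\cO)),\quad
 \cP=\Shv(G(\cO)\backslash G(\cK)/\Iw).
\]
Under convolution, $\cH$ and $\cS$ are rigid monoidal and $\cP$ is a bimodule. Convolution preserves purity. Convolution with an object $F$ of any of the three categories has a left adjoint, given by convolution with an object $F^\vee$. Up to twist $F^\vee$ also gives the right adjoint, and it is pure if $F$ is.

For $w$ in the extended affine symmetric group, let $\Delta_w$ and $\nabla_w$ be the $!$- and $*$-extensions of the constant sheaf on $\Iw\,w\,\Iw$. We use two standard facts.
\begin{enumerate}
\item[(H1)] If lengths add, then $\Delta_x*\Delta_y\cong\Delta_{xy}$ and $\nabla_x*\nabla_y\cong\nabla_{xy}$. Up to twist, $\Delta_{w^{-1}}$ is the inverse of $\nabla_w$.
\item[(H2)] If $B$ is pure, then $B*\Delta_w$ and $\Delta_w*B$ lie in $\ext{\Delta_x:\text{all }x}$.
\end{enumerate}
For dominant coweights $\lambda$ there are analogous objects $\Delta_\lambda,\nabla_\lambda\in\cS$, and every pure object of $\cS$ lies in $\ext{\Delta_\lambda:\text{all }\lambda}$.

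We identify $GL_d$ with its Langlands dual. Let $Y=\g/G$ and $\widetilde Y=\widetilde\g/G$, where $\widetilde\g\to\g$ is the Grothendieck--Springer map.

\begin{theorem}[{\cite{BF08}, \cite{ABG04}, \cite[Theorem~1.4]{MR18}}]\label{thm:satake}
There is a monoidal equivalence $\cS\simeq\Perf(Y)$, under which each $V\otimes\sO$ comes from a pure object $\IC_V$. There is a compatible equivalence of module categories $\cP\simeq\Perf(\widetilde Y)$, sending the constant sheaf on $G(\cO)$ to $\sO$. Both identify equivariant cohomology with restriction to the Kostant slice.
\end{theorem}

On pure objects, cohomology and Kostant restriction are fully faithful functors to representations of the universal centralizer $J$. They turn the actions into tensor products, which gives the compatibility; see also \cite[\S6]{LPY25}. There are no morphisms of degree $j\neq0$ between these objects on either side, so the additive equivalences lift to stable $\infty$-categories.

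\begin{theorem}[{\cite[\S1.2]{Gin25}}]\label{thm:ginzburg}
The image of $\nabla_\lambda$ in $\Perf(Y)$ is a sheaf in degree zero. It equals the underived direct image of its restriction to the regular locus $\g^{\mathrm{reg}}$.
\end{theorem}

\subsection{Kernels and gluing}
Here $G$ may be a product of general linear groups.

\begin{theorem}[\cite{BZNP17}]\label{thm:kernel}
Let $Z\to Y$ be a morphism, where $Z$ is the quotient of a smooth quasi-projective variety by a reductive group. Integral transforms give an equivalence
\[
 \Coh(\widetilde Y\times_YZ)\simeq\Fun_{\Perf(Y)}\bigl(\Perf(\widetilde Y),\Perf(Z)\bigr),
\]
and composition of functors is convolution of kernels.
\end{theorem}

All fiber products are derived. For a bimodule $\cC$ over a monoidal category $\mathcal A$, put $\operatorname{Tr}(\mathcal A,\cC)=\cC\otimes_{\mathcal A\otimes\mathcal A^{\mathrm{rev}}}\mathcal A$. Let $\tr\colon\cC\to\operatorname{Tr}(\mathcal A,\cC)$ be the canonical functor.

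\begin{theorem}[{\cite[Theorem~3.1]{BZN21}}]\label{thm:glue}
Let $Z\to Y\times Y$ be a morphism, with $Z$ as above. Consider the correspondence
\[
 \widetilde Z=Z\times_{Y\times Y}(\widetilde Y\times\widetilde Y)
 \xleftarrow{\ \iota\ }Z\times_{Y\times Y}\widetilde Y
 \xrightarrow{\ p\ }Z\times_{Y\times Y}Y .
\]
The functor $p_*\iota^*$ induces an equivalence
\[
 \operatorname{Tr}\bigl(\Coh(\widetilde Y\times_Y\widetilde Y),\Coh(\widetilde Z)\bigr)\simeq\Coh_{\Theta}(Z\times_{Y\times Y}Y),
 \qquad \Theta=p_*\iota^!\,T^{*-1}\widetilde Z .
\]
\end{theorem}

Here $T^{*-1}$ is the space of singular covectors. A covector lies in $\Theta$ if, at some point above it, its pullback along $p$ is also a pullback along $\iota$. The $\Gm$-equivariant form follows from the cited one, since being an equivalence can be checked after de-equivariantization.

\section{Vortex lines}\label{sec:vortex}

\subsection{The category of a five-brane}
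Let $v$ be a brane with multiplicities $l,r$, and put $d=\max(l,r)$. Define a $G_v$-variety $X_v$ by
\[
 X_v=\Hom(\mathbf F^r,\mathbf F^l)\ \ (\text{NS5}),\qquad
 X_v=GL_d\times\mathbf F^d\ \ (\text{D5}),\qquad
 X_v=GL_d\ \ (\text{empty}).
\]
The factor $GL_l$ acts on the left, and it also acts on the vector of a D5 brane. The factor $GL_r$ acts on the right. Then $\fN(D)=\bigl(\prod_vX_v\bigr)/G_D$. The case $d=0$ is trivial, and we exclude it from the proofs.

Modulo $\Iw\times\Iw$, a point of $X_v(\cK)$ has the following meaning. For an NS5 brane it is a $\cK$-linear map $\phi$ from a space with a lattice chain $L'$ to a space with a lattice chain $L$. For a D5 brane it is a space with two chains $L,L'$ and a vector $u$. For the empty brane, omit $u$ here and below.

A sheaf has \emph{level $n$} if it is extended by zero from the locus
\[
 \phi(L'_0)\subset t^{-n}L_0,\qquad\text{respectively}\qquad
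 t^nL_0\subset L_0'\subset t^{-n}L_0,\ \ u\in t^{-n}L_0,
\]
and is pulled back from the stack that remembers $\phi|_{L_0'}$, respectively $u$, only modulo $t^nL_0$. Up to pro-unipotent automorphisms, that stack has finite type. The preimages of its points are the \emph{strata} of level $n$. Its automorphism groups are solvable. They are also connected, being open in affine spaces of matrices.

Let $\cC_v$ be the union over $n$ of the categories of $\Iw\times\Iw$-equivariant graded sheaves of level $n$. Define $\cC_v^{\sph}$ in the same way, with $G_v(\cO)$ in place of $\Iw\times\Iw$. By convolution they are bimodules over the categories $\cH$, respectively $\cS$, of $GL_l$ and $GL_r$. On each side, one may twist the action of the component $\operatorname{val}\det=k$ by $\langle ck\rangle$, for a fixed integer $c$. This only affects gradings. We fix the choice in Proposition~\ref{prop:sph}.

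For an NS5 brane and an $\Iw\times\Iw$-stable lattice $\Lambda\subset X_v(\cK)$, let $\delta_\Lambda$ be the constant sheaf on $\Lambda$. For a D5 brane and an $\Iw$-stable lattice $\Lambda\subset\cK^d$, let $\delta_\Lambda$ be the constant sheaf on $\Iw\times\Lambda$. Let $\delta\in\cC^{\sph}_v$ be the constant sheaf on $X_v(\cO)$. For an orbit or a stratum $S$, the two extensions of its constant sheaf are $\Delta_S$ and $\nabla_S$.

\subsection{Orbits}
Call a point of $X_v(\cK)$ \emph{nondegenerate} if $\phi$ has maximal rank, respectively if $u\ne0$.

\begin{lemma}\label{lem:orbits}
\begin{enumerate}
\item Let $O$ be a nondegenerate $\Iw\times\Iw$-orbit. Then $O$ is open and dense in the support of some $\Delta_x*\delta_\Lambda*\Delta_y$. Moreover,
\[
 \Delta_O\in\ext{\Delta_x*\delta_\Lambda*\Delta_y[-k]\ :\ 0\le k\le d,\ \text{all }x,y,\Lambda}.
\]
\item The intersection complex of a nondegenerate $G_v(\cO)$-orbit is a summand of a twist of some $\IC_V*\delta*\IC_{V'}$.
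\end{enumerate}
\end{lemma}

\begin{proof}
\emph{NS5 branes.} By transposition assume $r\le l$, so that $\phi$ is injective. Let $f\colon\Z\to\Z$ be strictly increasing, with $f(i+r)=f(i)+l$. Put
\[
 \Lambda_f=\{\phi:\phi(L'_i)\subset L_{f(i)}\text{ for all }i\}.
\]
Let $O_f\subset\Lambda_f$ be the locus where the $r$ maps $L_i'/L'_{i-1}\to L_{f(i)}/L_{f(i)-1}$ are nonzero. It is a single orbit, because such a $\phi$ sends a basis adapted to $L'$ to part of a basis adapted to $L$. It is the complement of $r$ independent hyperplanes, and all their intersections are stable lattices. Inclusion and exclusion resolves $\Delta_{O_f}$ by sums of sheaves $\delta_\Lambda$ in degrees $0,\dots,r$.

For any injective $\phi$, the lattices $\phi^{-1}(L_i)$ form a complete chain $L''$ once repetitions are deleted. With respect to $L''$, the map $\phi$ lies in some $O_f$. Let $y$ be the relative position of $L''$ and $L'$. Since $\phi$ determines $L''$, its orbit $O$ satisfies $\Delta_O=\Delta_{O_f}*\Delta_y$. This proves (1).

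A spherical orbit is determined by the relative position $\lambda$ of $\phi^{-1}(L_0)$ and $L_0'$. Consider the pairs $(L_0'',\phi)$ such that $\phi(L_0'')\subset L_0$ and $(L_0'',L_0')$ has position at most $\lambda$. This space maps properly and birationally onto the orbit closure. The decomposition theorem gives (2).

\emph{D5 branes.} Let $w$ be the relative position of $L$ and $L'$, and let $E$ be the $\cO$-order of endomorphisms preserving both chains. Then $\Lambda=Eu$ is a lattice. As $E$ is semilocal, the $E^\times$-orbit of $u$ is the set of all generators of $\Lambda$. As $E/\operatorname{rad}E\cong\mathbf F^d$, this set is the complement of at most $d$ independent hyperplanes. Their intersections are again $E$-stable lattices.

So it suffices to prove the following for every $E$-stable lattice $\Lambda$: the $!$-extension of the constant sheaf on the locus $\{(L,L')\text{ in position }w,\ u\in\Lambda\}$ has the form $\Delta_x*\delta_{\Lambda'}*\Delta_y$. Let $L''$ be the complete chain whose members between $t\Lambda$ and $\Lambda$ are the lattices $t\Lambda+(\Lambda\cap L_i)$. It is fixed by $E^\times$. Hence it lies in an apartment containing $L$ and $L'$, and no wall separates it from both. Therefore $w=xy$ with lengths adding, where $x$ and $y$ are the positions of $(L,L'')$ and $(L'',L')$. Since $\Lambda$ is a member of $L''$, the claim follows.

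For (2), let $E$ preserve only $L_0$ and $L_0'$. Again $\Lambda=Eu$ lies in every half-apartment containing both. So the positions of $(L_0,\Lambda)$ and $(\Lambda,L_0')$ add up to that of $(L_0,L_0')$. The corresponding convolution space, with $u$ in the middle lattice, maps properly and birationally onto the orbit closure.
\end{proof}

\subsection{Purity}

\begin{proposition}\label{prop:purity}
\begin{enumerate}
\item Each level has finitely many strata. The category $\cC_v$ is generated by pure objects, and each of them is a summand of a sum of objects $B*\delta_\Lambda*B'$ with $B,B'$ pure. The category $\cC_v^{\sph}$ is generated by the objects $\IC_V*\delta*\IC_{V'}$.
\item For pure $P,P'\in\cC_v$ and all $x,y$, we have $H^j(\Delta_x*P*\Delta_y,P')=0$ unless $j=0$.
\item For pure $P$ and a stratum $S$ of any level, $H^j(\Delta_S,P)$ and $H^j(P,\nabla_S)$ vanish unless $-d\le j\le0$.
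\end{enumerate}
\end{proposition}

\begin{proof}
(1) Fix a level. Let $U_k$ be the open part of its support on which some maximal minor of $\phi$, respectively some coordinate of $u$, has valuation at most $k$. By the description of orbits above, $U_k$ is a finite union of orbits. The codimension of its complement tends to infinity with $k$. The strata of the given level have bounded codimension, so for large $k$ all of them meet $U_k$. Hence there are finitely many, and each contains a dense nondegenerate orbit $O$.

Since stabilizers are connected, the intersection complexes of the strata generate the category. By Lemma~\ref{lem:orbits}(1), $\overline O$ is the image of a proper map from a smooth space, namely the twisted product of a lattice with two Bott--Samelson varieties. The decomposition theorem gives the claim. The spherical case follows in the same way from Lemma~\ref{lem:orbits}(2).

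(2) By (1), adjunction and (H2), we may assume that $P=\delta_\Lambda$ and $P'=\delta_{\Lambda'}$. Consider an NS5 brane. Then $\Delta_x*\delta_\Lambda*\Delta_y$ is the $!$-image of the constant sheaf on the stack $(x\Lambda y)/K$, where
\[
 K=(\Iw\cap x\,\Iw\,x^{-1})\times(\Iw\cap y^{-1}\Iw\,y).
\]
By adjunction, we are computing the $K$-equivariant cohomology of the lattice $x\Lambda y$ with supports in the sublattice $x\Lambda y\cap\Lambda'$. By the Thom isomorphism this is a twist of $H^*(BK)$, which lies in $j=0$.

For a D5 brane, $\delta_{\Lambda'}$ is supported on $L=L'$, so the group vanishes unless $y=x^{-1}$. In that case it is again the cohomology of a lattice with supports in a sublattice, equivariant for $\Iw\cap x\,\Iw\,x^{-1}$.

(3) For a nondegenerate orbit $O$, the bound on $H^j(\Delta_O,P)$ follows from (2) and Lemma~\ref{lem:orbits}(1). It therefore holds for the $!$-extension from $S\cap U_k$, which is an iterated extension of such objects $\Delta_O$. The cone of the map from this sheaf to $\Delta_S$ is supported in large codimension, while $P$ has a fixed level. So any given $\Ext^i(\Delta_S,P)$ agrees with the corresponding group for $S\cap U_k$ once $k$ is large. This proves the first bound. The second follows by Verdier duality at a level containing both $S$ and $P$.
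\end{proof}

\subsection{Gluing}\label{subsec:gluing}
Put $\cC_D=\bigotimes_v\cC_v$, and let $\cH_D$ be the tensor product of the Hecke categories of the groups $GL_{d_I}$. Each interval has one brane on its left and one on its right, so $\cC_D$ is an $\cH_D$-bimodule.

\begin{definition}
The category of unipotent vortex lines is $\cV(D)=\operatorname{Tr}(\cH_D,\cC_D)$. For a representation $V$ of $G_D$, the line $W_V$ is the image under $\tr$ of the spherical sheaf $\IC_V*(\boxtimes_v\delta)$, pulled back to $\cC_D$.
\end{definition}

The next lemma explains the geometric meaning of this definition. It is not needed in the proofs. Put $X=\prod_vX_v$, and let
\[
 \pi\colon X(\cK)/\Iw\to X(\cK)/G_D(\cK)
\]
be the map to the loop space of $\fN(D)$. Let $R$ be the fiber square of $\pi$, with projections $p_1,p_2$. It is the union of closed pieces $R_{\le w}$, indexed by Schubert varieties.

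\begin{lemma}
For $F,F'\in\cC_D$, the total morphism space from $\tr F$ to $\tr F'$ is
\[
 \varinjlim_w\ \Ext^*_{R_{\le w}}(p_1^*F,p_2^!F').
\]
\end{lemma}

\begin{proof}
By rigidity, $\Ind\cV(D)$ is the category of modules in $\Ind\cC_D$ over the inner endomorphism algebra $\mathcal R$ of the unit of $\cH_D$, taken in $\Ind(\cH_D\otimes\cH_D^{\mathrm{rev}})$. So morphisms from $\tr F$ to $\tr F'$ are morphisms from $F$ to $\mathcal R*F'$. The object $\mathcal R$ represents
\[
 A\boxtimes B\mapsto\Hom(A*B,\mathbf 1)=\Hom(A\otimes\mathrm{inv}^*B,\omega),
\]
where $\omega$ is the dualizing sheaf of the affine flag variety. Hence $\mathcal R$ is the colimit of the direct images, under $g\mapsto(g,g^{-1})$, of the dualizing sheaves of Schubert varieties. The formula follows by base change.
\end{proof}

Since $\pi$ is ind-proper, this is the base change formula for $\Ext^*(\pi_!F,\pi_!F')$, with the colimit convention of \cite{BFN18}. Thus $\cV(D)$ is the category generated by the sheaves $\pi_!F$ on the loop space of $\fN(D)$. For products of sheaves $\delta_\Lambda$, the morphism spaces are the Borel--Moore homology groups that define Iwahori Coulomb branch algebras.

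\section{The spherical mirror of a five-brane}\label{sec:sph}

\begin{proposition}\label{prop:sph}
For a suitable choice of the twists in the convolution actions, there is an equivalence of $\cS$-bimodules
\[
 \cC_v^{\sph}\simeq\Perf(M_v/G_v),\qquad\delta\mapsto\sO .
\]
The two actions on the target are given by pullback along $B_L$ and $B_R$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:purity}(1), $\delta$ generates the bimodule. By rigidity and Theorem~\ref{thm:satake}, $\cC_v^{\sph}$ is then the category of perfect equivariant modules over the inner endomorphism algebra $\fA$ of $\delta$. This is a graded $G_v$-equivariant algebra over $\C[\mathfrak{gl}_l\times\mathfrak{gl}_r]$. We must identify it with $\C[M_v]$.

\emph{Step 1: reduction to the regular locus.}
Let $G_\lambda$ be the Levi subgroup centralizing a coweight $\lambda$. As in Proposition~\ref{prop:purity}(2), the space $H^\bullet(\Delta_\lambda*\delta*\Delta_\nu,\delta)$ lies in $j=0$. For an NS5 brane it is a twist of $H^*(BG_\lambda\times BG_\nu)$. For the other branes it is zero unless $\nu$ is dual to $\lambda$, and then it is a twist of $H^*(BG_\lambda)\cong H^*(BG_\nu)$. In every case it is free over $H^*(BG_\nu)$.

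It follows that $\fA$ lies in degree zero. It also follows that, for fixed $V$, the inner Hom from $\IC_V*\delta$ to $\delta$ for the right action has free costalks in degree $j=0$. So this inner Hom is a filtered colimit of iterated extensions of twists of the $\nabla_\nu$. By Theorem~\ref{thm:ginzburg}, sections of $\fA$ extend uniquely across the locus where $B_R$ is not regular. The same holds for $B_L$. Thus $\fA$ is determined by its restriction to the product of the Kostant slices, with the action of the universal centralizer $J$.

\emph{Step 2: the Kostant restriction.}
By Theorem~\ref{thm:satake}, this restriction is the equivariant cohomology of the inner endomorphism object. That object is the ring object of \cite{BFN19}; see also \cite[\S8]{BZSV24}. So the restriction is a Coulomb branch algebra $\mathcal A$. For the NS5, D5 and empty branes it is, respectively, the algebra of
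\[
 (GL_l\times GL_r,\ \Hom(\C^r,\C^l)),\qquad(GL_d,\ \C^d),\qquad(GL_d,\ 0).
\]
In the last two cases the ring object is pushed forward along the diagonal.

Let $\fc$ be the space of pairs of monic polynomials $(\chi_L,\chi_R)$, with roots $x_i$ and $y_j$. In the last two cases impose $\chi_L=\chi_R$. Let $\fc^\bullet\subset\fc$ be the open set where, up to sign, at most one root or weight of the theory vanishes. The algebra $\mathcal A$ is flat over $\fc$ \cite{BFN18}.

Let $Z\subset M_v$ be the preimage of the Kostant slices. On $Z$ we may take $V_L=\C[s]/\chi_L$ and $V_R^*=\C[s]/\chi_R$. Where no root or weight vanishes, and after ordering the roots, both $Z$ and $\operatorname{Spec}\mathcal A$ are trivial $J$-torsors. For a triangle, the coordinates on $Z$ are $\beta(x_i)$ and $\alpha(y_j)$. On $\operatorname{Spec}\mathcal A$ they are the abelian monopole operators $u_i$ and $u'_j$ of the same $J$-weights. For the other branes we use the values at $x_i$ of the map $V_R\to V_L$, which commutes with $s$. We identify the torsors by these coordinates.

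The identification extends over $\fc^\bullet$. To see this, compare with the local forms of $\mathcal A$ in \cite[\S\S4--5]{BFN18}.
\begin{itemize}
\item Near $x_i=x_{i'}$, the Coulomb branch is $J$: the $u_i$ are the values of a unit of $\C[s]/\chi_L$. In a triangle, $\chi_L$ and $\chi_R$ are coprime there. So $\beta$ and $\alpha$ determine $\mathsf A$, and $\im\mathsf A\subset\C[B_L]\beta$. Then (S2) says that $\beta$ is a unit. Likewise (S1) says that $\alpha$ is a unit, which handles $y_j=y_{j'}$. For the other branes, the map $V_R\to V_L$ is an arbitrary unit.
\item Near $x_i=y_j$, the Coulomb branch has the equation $u_iu'_j=(x_i-y_j)w$. Here $w$ and the other monopole operators are invertible. The triangle has the equation
\[
 \beta(x_i)\alpha(y_j)=-(x_i-y_j)\mathsf A_{ij}.
\]
Conditions (S1) and (S2) say that $\mathsf A_{ij}$ and the other values of $\beta$ and $\alpha$ are invertible.
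\item Near $x_i=0$, for a D5 brane, the two equations are $u_iu_i^-=x_i$ and $\mathsf C(x_i)\mathsf C'(x_i)=x_i$.
\end{itemize}
Within each of the two families of coordinates, the degree does not depend on the index. So the two gradings differ by a central cocharacter of $G_v$. We choose the twists in the convolution actions to cancel it.

\emph{Step 3: codimension two.}
Let $M_v^\bullet\subset M_v$ be the locus over $\fc^\bullet$ where $B_L$ and $B_R$ are regular. Steps 1 and 2 and the flatness of $\mathcal A$ give $\fA\cong\C[M_v^\bullet]$. Since $M_v$ is smooth, it remains to show that $M_v\setminus M_v^\bullet$ has codimension at least two.

This is clear for the empty brane. For a D5 brane, the loci $\det\mathsf C\ne0$ and $\det\mathsf C'\ne0$ are copies of $T^*GL_d$, and the complement of their union has codimension two.

For a triangle, Step 2 shows that regularity is automatic over $\fc^\bullet$. So it suffices to show that $M_v\to\fc$ is flat. Assume $l\ge r$. By \eqref{eq:normal}, $M_v$ is the product of $GL_l$ with the space of tuples $(B_R,\alpha,\gamma,\psi)$. Here $\gamma\in V_R$, the polynomial $\psi$ is monic of degree $l-r$, and $\psi(B_L)\beta=\mathsf A\gamma$. In these coordinates
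\[
 \chi_L=\chi_R\,\psi+\alpha\operatorname{adj}(s-B_R)\,\gamma .
\]
Thus giving $(\chi_L,\chi_R)$ is equivalent to giving $\psi$, $\chi_R$ and the numbers $\alpha B_R^i\gamma$ for $0\le i<r$. The last two items are $2r$ homogeneous functions of $(B_R,\alpha,\gamma)$. Stratify their common zero set by $k=\dim\C[B_R]\gamma$. Each piece has dimension
\[
 k(r-k)+\bigl(r^2-k(r-k)-r\bigr)+k+(r-k)=r^2 .
\]
The four terms count the subspace, a nilpotent $B_R$ preserving it, $\gamma$ and $\alpha$. So the zero set has codimension $2r$, and the map is flat.
\end{proof}

\section{Going around the cylinder}\label{sec:cyl}

\subsection{Statement}
In this section $\cH$ is the Hecke category of $GL_d$. For $1\le k\le d$ and $i\in\Z$, let $\Xi_k^{(i)}$ be the constant sheaf on the parahoric subgroup with simple reflections $s_{i+1},\dots,s_{i+k-1}$. We picture $d$ strands on a cylinder, of which those numbered $i+1,\dots,i+k$ are merged. For fixed $k$, these objects are conjugate under elements of length zero. Let $\cI_k$ be the thick two-sided ideal that they and their twists generate. It is closed under duals, and $\cI_1=\cH$.

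In $\Ind\cH$ there is a localization triangle
\[
 e_k\to\mathbf 1\to a_k,
\]
with $e_k\in\Ind\cI_k$ and $a_k$ right orthogonal to $\cI_k$. By rigidity, $\cI_k*a_k=0$. The object $a_d$ measures what spherical objects cannot see.

\begin{theorem}\label{thm:cyl}
Let $\cC$ be a small left $\cH$-module category. Suppose that for all $F,F'\in\cC$ there is a constant $c$ such that
\begin{equation}\label{eq:bound}
 H^j(\Delta_w*F,F')=0\qquad\text{for all }w\text{ and all }j<-c .
\end{equation}
Then $H^\bullet(a_d*F,F')=0$ for all $F,F'\in\cC$. The analogous statement holds for right modules.
\end{theorem}

\subsection{Two lemmas}
Call an object of $\Ind\cH$ \emph{connective} if it lies in the closure of the pure objects under colimits and extensions. This class is stable under $[1]$, under summands, and under convolution with pure objects.

\begin{lemma}\label{lem:conn}
The objects $a_k$ are connective.
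\end{lemma}

\begin{proof}
The ideal $\cI_k$ is generated, as a thick subcategory, by pure objects $P$. One constructs $a_k$ from $\mathbf 1$ by repeatedly taking the cone of all maps from the objects $P[j]$, and passing to the colimit. If $Q$ is connective, then $H^j(P,Q)=0$ for $j>0$. So only shifts $P[j]$ with $j\ge0$ are used, and each cone is again connective.
\end{proof}

Let $k<d$ and put $c_i=s_{i+1}s_{i+2}\cdots s_{i+k}$. This permutation moves the merged strands past the next strand.

\begin{lemma}\label{lem:step}
There is a triangle
\[
 \Xi_{k+1}^{(i)}\to\nabla_{c_i}*\Xi_k^{(i)}\to Q_i[1],
\]
where $Q_i$ is pure and is a summand of $\Xi_k^{(i+1)}*Q_i$.
\end{lemma}

\begin{proof}
The quotient of the parahoric of $\Xi^{(i)}_{k+1}$ by that of $\Xi_k^{(i)}$ is $\PP^k$. The object $\nabla_{c_i}*\Xi_k^{(i)}$ is the pullback of $j_*\C$, where $j$ is the inclusion of the open cell. Pull back the Gysin triangle
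\[
 \C_{\PP^k}\to j_*\C\to\C_{\PP^{k-1}}[-1](-1)=\C_{\PP^{k-1}}\langle-1\rangle[1].
\]
The hyperplane $\PP^{k-1}$ is stable under the parahoric of $\Xi_k^{(i+1)}$. Hence $\Xi_k^{(i+1)}*Q_i$ is $Q_i$ tensored with the cohomology of a flag variety.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cyl}}
Let $\mathcal Z\subset\Ind\cH$ consist of the objects $T$ such that $H^\bullet(T*F,F')=0$ for all $F,F'\in\cC$. It is closed under colimits and shifts. By rigidity it is a two-sided ideal. We prove that $a_k\in\mathcal Z$ by induction on $k$, starting from $a_1=0$.

Assume that $a_k\in\mathcal Z$ and $k<d$. In the triangle
\[
 e_k*a_{k+1}\to a_{k+1}\to a_k*a_{k+1}
\]
the last term lies in $\mathcal Z$. To treat the first term, it suffices to show that
\[
 T=\Xi_k^{(0)}*B*a_{k+1}\ \in\ \mathcal Z\qquad\text{for every pure }B.
\]

Let $\mathcal T_i$ be the class of summands of objects $\Xi_k^{(i)}*B*a_{k+1}$ with $B$ pure. Its members are connective, by Lemma~\ref{lem:conn}. Since $\cI_{k+1}*a_{k+1}=0$, Lemma~\ref{lem:step} gives
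\[
 \nabla_{c_i}*\Xi_k^{(i)}*B*a_{k+1}\cong Q_i*B*a_{k+1}[1],
 \qquad\text{hence}\qquad
 \nabla_{c_i}*\mathcal T_i\subset\mathcal T_{i+1}[1].
\]

The word $w_n=c_{n-1}\cdots c_1c_0$ is reduced for every $n$. Indeed, on the universal cover of the cylinder, each crossing moves a merged strand to the right past an unmerged one. So no two strands cross twice. By (H1), $\nabla_{w_n}*T\in\mathcal T_n[n]$. Inverting $\nabla_{w_n}$, we obtain
\[
 T\cong\Delta_{w_n^{-1}}*T_n[n]\qquad\text{with }T_n\text{ connective.}
\]

By (H2), the object $\Delta_{w_n^{-1}}*T_n$ lies in the closure of the twists of the $\Delta_w$ under colimits and extensions. These operations preserve the vanishing \eqref{eq:bound}, with the same constant $c$. Therefore
\[
 H^j(T*F,F')=0\qquad\text{for }j<n-c .
\]
As $n$ is arbitrary, $T\in\mathcal Z$. The statement for right modules follows by applying $g\mapsto g^{-1}$. \qed

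\section{The Iwahori mirror of a five-brane}\label{sec:iw}

\subsection{Statement}
Fix a brane $v$. In this section $\cH$, $\cS$, $\cP$, $Y$, $\widetilde Y$ refer to the group $G_v$, and we write the two actions as a single left action. For the factor $GL_r$ this means reversing all convolutions. Its factor of $\cP$ is then the category of the objects $F^\vee$, which duality again identifies with perfect complexes on $\widetilde\g/G$. Put
\[
 \widetilde M_v=M_v\times_{\g_v}\widetilde\g_v .
\]
Convolution, Proposition~\ref{prop:sph} and Theorem~\ref{thm:kernel} define an $\cH$-linear functor
\[
 \Phi\colon\cC_v\to\Fun_{\cS}(\cP,\cC_v^{\sph})\simeq\Coh(\widetilde M_v/G_v),
 \qquad \Phi(F)=(Q\mapsto Q*F).
\]

\begin{theorem}\label{thm:iw}
The functor $\Phi$ is an equivalence.
\end{theorem}

\subsection{Full faithfulness}
Let $Q\in\cP$ and $W\in\cC_v^{\sph}$. The functor $\Phi(Q^\vee*W)$ sends $Q'$ to $(Q'*Q^\vee)*W$, and $Q'*Q^\vee\in\cS$ is the inner Hom from $Q$ to $Q'$. The enriched Yoneda lemma gives
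\begin{equation}\label{eq:yoneda}
 H^\bullet\bigl(\Phi(Q^\vee*W),\Phi F'\bigr)=H^\bullet(W,Q*F')=H^\bullet(Q^\vee*W,F').
\end{equation}
The kernel of $\Phi(Q^\vee*W)$ is the product of the dual of $Q$ with $W$. Such products generate $\Perf(\widetilde M_v/G_v)$.

Extend $\Phi$ by colimits to a functor $\Ind\cC_v\to\Fun_\cS(\cP,\Ind\cC_v^{\sph})$. For $F\in\cC_v$ consider the triangle
\[
 e_l*F*e_r\to F\to F^a ,
\]
where $e_l$ and $e_r$ are the last projectors of Section~\ref{sec:cyl} for $GL_l$ and $GL_r$.

Convolution with the constant sheaf on $G_v(\cO)$ factors through $\cC_v^{\sph}$. So the first term is a colimit of objects $Q^\vee*W$, and \eqref{eq:yoneda} applies to it.

The object $F^a$ is an extension of $a_l*F$ and $e_l*F*a_r$. The latter is a colimit of objects $F''*a_r$ with $F''\in\cC_v$. By Proposition~\ref{prop:purity}(1) and (2), both actions satisfy \eqref{eq:bound}. Theorem~\ref{thm:cyl} therefore gives $H^\bullet(F^a,F')=0$ for all $F'\in\cC_v$.

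Finally, $\Phi(F^a)=0$. Indeed, $\cP$ is generated over $\cH$ by the constant sheaf $Q_0$ on $G_v(\cO)$. This object is a summand of both $Q_0*\Xi_l^{(0)}$ and $Q_0*\Xi_r^{(0)}$, and the two ideals annihilate $a_l$ and $a_r$. Combining the three observations, we get $H^\bullet(F,F')=H^\bullet(\Phi F,\Phi F')$.

Consequently, the image of $\Phi$ is a thick subcategory containing all perfect complexes.

\subsection{A uniform bound}

\begin{lemma}\label{lem:amp}
There is a constant $c\geq0$ such that, for every stratum $S$ of every level, the complexes $\Phi\Delta_S$ and $\Phi\nabla_S$ have cohomology only in degrees $[-c,c]$.
\end{lemma}

\begin{proof}
A very ample equivariant line bundle on the flag variety embeds $\widetilde M_v$ in $\PP^n\times M_v$, and $M_v$ is affine. By Beilinson's resolution of the diagonal, the amplitude of a coherent complex $K$ is bounded in terms of the amplitudes of the complexes $R\Gamma(K(i))$, $0\le i\le n$.

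For $|i|\le n$ and a representation $V$, we have
\[
 V\otimes\sO(i)=\Phi(R_i^\vee*\IC_V*\delta)
\]
for an object $R_i\in\cP$ independent of $V$. Each $R_i$ is built from finitely many shifts of pure objects. So $R_i^\vee*\IC_V*\delta$ is built from shifts of pure objects in a range independent of $V$.

Now apply full faithfulness and Proposition~\ref{prop:purity}(3). The groups $H^j(V\otimes\sO(i),\Phi\nabla_S)$ vanish outside a range of $j$ independent of $V$ and $S$. This bounds $\Phi\nabla_S$. In the same way, the groups $H^j(\Phi\Delta_S,V\otimes\sO(i))$ bound the complex $R\mathcal Hom(\Phi\Delta_S,\sO)$. Since $\widetilde M_v$ is quasi-smooth, $\sO$ is a dualizing complex. Duality is then an involution of bounded amplitude, which bounds $\Phi\Delta_S$.
\end{proof}

\subsection{Essential surjectivity}
It suffices to show that a coherent sheaf $K$, placed in degree zero, lies in the image. By truncating a locally free resolution, choose a perfect complex $\Phi F$ and a triangle
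\[
 K'\to\Phi F\xrightarrow{\ g\ }K
\]
such that $K'$ lies in degrees less than $-2c-2d$.

Fix a level containing $F$. The category of sheaves on each stratum is the bounded derived category of finitely generated graded modules over a polynomial ring in at most $2d$ variables. Glue the standard t-structures of the finitely many strata. Truncation gives a triangle $F'\to F\xrightarrow{h}F''$ with
\[
 F'\in\ext{\Delta_S[k]:k>c},\qquad F''\in\ext{\nabla_S[k]:k\le c+2d}.
\]
The term $2d$ bounds the length of free resolutions. By Lemma~\ref{lem:amp}, $\Phi F'$ lies in negative degrees, and $\Phi F''$ lies in degrees at least $-2c-2d$. Hence
\[
 \Hom(\Phi F',K)=0,\qquad\Hom(K',\Phi F'')=0,\qquad\Hom(K'[1],K)=0 .
\]

The first vanishing gives $\rho\colon\Phi F''\to K$ with $\rho\circ\Phi h=g$. The second gives $\sigma\colon K\to\Phi F''$ with $\sigma g=\Phi h$. Then $(\rho\sigma-1)g=0$, so $\rho\sigma-1$ factors through $K'[1]$. By the third vanishing, $\rho\sigma=1$. Thus $K$ is a summand of $\Phi F''$. This proves Theorem~\ref{thm:iw}. \qed

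\section{Mirror symmetry of line operators}\label{sec:main}

\subsection{Proof of Theorem~\ref{thm:A}}\label{subsec:proofA}
First apply Theorem~\ref{thm:iw} to the empty brane. Then $\cC_v$ is the Hecke category of $GL_d$, and $\cC_v^{\sph}$ is its spherical category. By duality, the target of $\Phi$ is the category of $\cS$-linear endofunctors of $\cP$ for $GL_d$, and $\Phi$ is the action functor. It is therefore a \emph{monoidal} equivalence. Taking the product over all intervals gives
\[
 \cH_D\simeq\Coh(\widetilde Y\times_Y\widetilde Y),\qquad Y=\g_D/G_D .
\]

Next put $Z=\prod_vM_v/G_v$. Since $\prod_vG_v=G_D\times G_D$, the moment maps give a morphism $Z\to Y\times Y$, and
\[
 Z\times_{Y\times Y}Y=\fM(D^!).
\]
Theorem~\ref{thm:iw} for the branes of $D$ gives $\cC_D\simeq\Coh(\widetilde Z)$. The Hecke categories act on the functor categories through their actions on $\cP$. By Theorem~\ref{thm:kernel}, these actions become convolution of kernels. Theorem~\ref{thm:glue} now gives
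\[
 \cV(D)\simeq\Coh_\Theta\bigl(\fM(D^!)\bigr).
\]

It remains to compute $\Theta$. A point of $\widetilde Z$ is a point $m\in\prod_vM_v$ together with Borel subalgebras $\mathfrak b,\mathfrak b'\subset\g_D$ containing the two components of its moment map. The defining equations take values in $\g_D/\mathfrak b\oplus\g_D/\mathfrak b'$, whose dual is the sum of the nilradicals $\mathfrak n\oplus\mathfrak n'$. By the moment map property, a singular covector is a pair $(e,e')\in\mathfrak n\oplus\mathfrak n'$ whose vector field vanishes at $m$.

A singular covector of $\fM(D^!)$ is an element $e\in\g_D$ with $e\cdot m=0$, and it pulls back to $(e,e)$. Let $B(m)\in\g_D$ be the common value of the two components of the moment map. Then $(m,e)\in\Theta$ if and only if some Borel subalgebra contains $B(m)$ and has $e$ in its nilradical. The equation $e\cdot m=0$ implies $[e,B(m)]=0$. So such a Borel subalgebra exists exactly when $e$ is nilpotent. Hence $\Theta=\cN$.

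Finally, $\Phi$ sends the pullback of $\IC_V*(\boxtimes_v\delta)$ to $V\otimes\sO_{\widetilde Z}$. Its image under $p_*\iota^*$ is $\xi_V\otimes p_*\sO$. The derived direct image of $\sO_{\widetilde\g}$ is $\sO_\g\otimes_{\C[\mathfrak t]^W}\C[\mathfrak t]$. By base change, $p_*\sO\cong\sO\otimes H^*(\mathcal B)$. \qed

\subsection{Proof of Theorem~\ref{thm:B}}\label{subsec:proofB}
(1) The category $\Coh_\cN(\fM(D^!))$ is a module over $\Perf(\fM(D^!))$. Its restriction to the smooth open substack $\X(D^!)$ is $\Coh(\X(D^!))$, because there are no nonzero singular covectors there. On ind-completions, restriction is a localization. Its kernel is generated by the tensor products of objects of $\Coh_\cN$ with a Koszul complex on semi-invariants cutting out the unstable locus. These generators are compact, so the Thomason--Neeman localization theorem gives the claim.

(2) Let $K,K'\in\Coh_\cN(\fM(D^!))$. Before taking $G_D$-invariants, $\Ext^*(K,K')$ is a finitely generated module over $A=\C[\mu^{-1}(0)\times\g_D]$, supported on $\cN$ \cite[\S4]{AG15}. Since $G_D$ is reductive, the invariants are finitely generated over $A^{G_D}$. It suffices to show that an invariant of positive degree in $e\in\g_D$ vanishes on $\cN$, because it then acts nilpotently.

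We may check the vanishing at a point $(m,e)\in\cN$ with closed orbit. Its stabilizer is reductive, and $e$ is a central element of the Lie algebra of the stabilizer. So $e$ is semisimple as well as nilpotent, and $e=0$. \qed

\subsection{The Hilbert scheme of points of \texorpdfstring{$\C^2$}{C2}}
Let $D$ have one brane of each type, with multiplicity $d$ on both arcs. Then $\fN(D)=(\mathfrak{gl}_d\oplus\mathbf F^d)/GL_d$. In the mirror triangle, $\mathsf A$ is invertible by \eqref{eq:normal}, and we use it to identify the two intervals. What remains is the derived ADHM stack
\[
 \fM(D^!)=\bigl\{(\mathsf C,\mathsf C',\alpha,\beta):[\mathsf C,\mathsf C']=\beta\alpha\bigr\}/GL_d .
\]
Its stable locus is $\operatorname{Hilb}^d(\C^2)$. So Theorem~\ref{thm:A} is a categorical form of the self-duality of the Hilbert scheme. Up to the factor $H^*(\mathcal B)$, the $k$th exterior power of the tautological bundle is mirror to a single minuscule Hecke modification of length $k$.

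\subsection{Comparison with the Hilburn--Yoo conjecture}\label{subsec:HY}
The conjecture is usually stated when the mirror is again a gauge theory $(G',N')$. This happens when $D^!$ can be turned into a quiver diagram by Hanany--Witten transitions. These transitions identify $\fM(D^!)$ with the derived cotangent stack of $N'/G'$ \cite[\S7]{NT17}.

Consider the function $\langle e\cdot n,n^*\rangle$ on $\g'\times N'\times N'^*$. It is linear both in $e$ and in $n^*$. Koszul duality \cite{Isi13} in the first variable identifies its graded matrix factorizations with coherent sheaves on the cotangent stack. Koszul duality in the last variable identifies them with graded coherent sheaves on the derived stack
\[
 \{(e,n)\in\g'\times N':e\cdot n=0\}/G' .
\]
Singular support in $\cN$ becomes the condition that $e$ is nilpotent on the ordinary support. For nilpotent $e$, the pair $(e,n)$ is the connection $d+e\,dt/t$ together with a flat section. This is the sense in which Theorem~\ref{thm:A} is the unipotent part of the conjecture. Wilson lines alone see only the formal neighborhood of $e=0$.

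The parameter exchange of \cite{LR26} is visible in the simplest Wilson lines. The bundle $\det\xi_I$ on the mirror comes from the Hecke modification by a central element $t^{\pm1}$ at the interval $I$. That modification is the action of a cocharacter of the symplectic torus of $\X(D)$. Identifying determinant classes of the mirror with such cocharacters is the basis of the Goresky--MacPherson pairing.

\end{document}
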